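# Finite time gradient blow-up for variational solutions to nonlocal double phase parabolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that vector-valued variational solutions to
$$\partial_tu+P.V.\int_{\mathbb R^N}\Big(\frac{|u(x,t)-u(y,t)|^{p-2}}{|x-y|^{N+sp}}+a(x,y)\frac{|u(x,t)-u(y,t)|^{q-2}}{|x-y|^{N+s'q}}\Big)(u(x,t)-u(y,t))\,dy=0$$
can lose Lipschitz continuity at an interior point in finite time, starting from smooth compactly supported data. This happens for every $p>5$, all large $N$ and all $s$ close to $1$, whenever $q\ge p$, $s'q<sp$ and $a\ge0$ is bounded. The case $a\equiv0$ shows that the DiBenedetto–Friedman gradient bound fails for the parabolic fractional $p$-Laplace system.

## 1. Introduction

### 1.1. The problem

Write $J_p(v)=|v|^{p-2}v$. We study maps $u$ with values in $\mathbb R^{N+1}$ which solve
$$\partial_tu+P.V.\int_{\mathbb R^N}\frac{J_p(u(x,t)-u(y,t))}{|x-y|^{N+sp}}+a(x,y)\frac{J_q(u(x,t)-u(y,t))}{|x-y|^{N+s'q}}\,dy=0. \tag{1.1}$$
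Here $s,s'\in(0,1)$, the coefficient $a\ge0$ is symmetric, measurable and bounded, and
$$p\le q,\qquad s'q<sp. \tag{1.2}$$

Prasad and Tewary [24] proved local boundedness for scalar variational solutions of (1.1). Their theorem is an early step in the programme of extending the regularity theory of the parabolic $p$-Laplacian to nonlocal operators. The central result of the local theory is the gradient estimate of DiBenedetto and Friedman [11], which holds for equations and for systems alike. Its nonlocal version is now known for equations. We prove that it is false for systems, even when $a\equiv0$, and that the singularity is created by the evolution from smooth data.

The cause can be seen in the Bourgain–Brezis–Mironescu limit $s\to1$ [4]. There the energy density becomes the spherical mean of $|Du\,\omega|^p$. For scalar functions this is a multiple of $|Du|^p$, but for maps it is not a function of $|Du|$: diffusion is faster in the directions which are stretched more. In our solutions, a steep radial component feeds the gradient of the other components through this anisotropy. They in turn drive a focusing front which keeps the radial component steep.

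### 1.2. Background

For the scalar equation with $a\equiv0$, local boundedness was proved in [12, 26], Hölder continuity in [1, 17], and higher Hölder regularity in [5]. Lipschitz bounds are due to Jesus, Sobral and Urbano [15] and to Prasad [23]; the latter covers the whole range $sp>p-1$, which contains our examples. Hölder gradient estimates were obtained by Giovagnoli, Jesus and Silvestre [14]. For the stationary equation, see Lee, Ok and Song [16]. Conditions such as (1.2) appear in the double phase theory of De Filippis and Palatucci [9]. Partial regularity for nonlocal systems with quadratic growth is developed in [8].

In the local setting, everywhere regularity for the $p$-Laplace system goes back to Uhlenbeck [28] and to [11]. The classical counterexamples for systems, whether stationary [10, 22, 27] or evolutionary [21, 25], design the coefficients or the integrand to fit a chosen singular map. Here the system is prescribed.

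Several ideas are borrowed. Our profiles are modelled on the focusing solutions of Aronson–Graveleau [2] and Gil–Vázquez [13], and are found by a shooting argument of Ważewski type. Accretivity modulo finite rank, and the removal of unstable modes by Brouwer's theorem, are established tools of blow-up theory [7, 19, 20].

### 1.3. Definition

Let $\Omega\subset\mathbb R^N$ be open and bounded. Extend $v\in L^2(\Omega;\mathbb R^{N+1})$ by zero and set
$$\mathcal F(v)=\iint\frac{|v(x)-v(y)|^p}{2p|x-y|^{N+sp}}+a(x,y)\frac{|v(x)-v(y)|^q}{2q|x-y|^{N+s'q}}\,dx\,dy.$$
The following notion comes from [3, 18, 24].

**Definition 1.1.** Let $\mathcal F(u_0)<\infty$. A map $u\in C([0,\infty);L^2(\Omega))$ is a *variational solution* of (1.1), with initial datum $u_0$ and zero exterior data, if
$$\int_0^T\!\!\int_\Omega\partial_tv\cdot(v-u)\,dx\,dt+\int_0^T\big(\mathcal F(v)-\mathcal F(u)\big)dt\ge\tfrac12\|(v-u)(T)\|_{L^2}^2-\tfrac12\|v(0)-u_0\|_{L^2}^2$$
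for all $T>0$ and all $v\in H^1(0,T;L^2(\Omega))$ with $\mathcal F(v)\in L^1(0,T)$.

### 1.4. Main Results

**Theorem 1.2 (Blow-up from smooth data).** *Let $p>5$. There is $N_0(p)$, and for each $N\ge N_0$ there is $s_0(p,N)<1$, such that for every $s\in(s_0,1)$ the following holds with some $\gamma\in(0,s)$ and $\theta=sp-\gamma(p-2)$.*

*Assume (1.2), let $\Omega$ be any bounded open set, and let $x_0\in\Omega$. Then there are $u_0\in C_c^\infty(\Omega;\mathbb R^{N+1})$ and $T,c>0$ such that the variational solution satisfies $|u|\le1$ and*
$$\operatorname*{ess\,osc}_{B_r(x_0)}u(\cdot,T-r^\theta)\ge c\,r^\gamma\qquad\text{for all small }r>0.$$
*In particular, on every ball centred at $x_0$, the Lipschitz seminorm and even the $C^{0,s}$ seminorm of $u(\cdot,t)$ tend to infinity as $t\uparrow T$.*

The singularity is asymptotically self-similar, with the following profile.

**Theorem 1.3 (Self-similar blow-up).** *For $p,N,s,\gamma,\theta$ as above, there are $V\in C^2(\mathbb R^N;\mathbb R^{N+1})$ and $c>0$ such that*
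$$|V(y)-V(y')|\approx|y-y'|(1+|y|+|y'|)^{\gamma-1},\qquad |D^2V(y)|\le C(1+|y|)^{-3/4}, \tag{1.3}$$
*and $u=R^\gamma V(x/R)$, with $R^\theta=c(T-t)$, solves (1.1) with $a\equiv0$ in $\mathbb R^N\times(-\infty,T)$.*

**Remark 1.4.** The proof does not give numerical values for $N_0$ and $s_0$. The restriction $p>5$ is essential only in Lemma 4.1. We do not claim that solutions are regular for $p\le5$.

### 1.5. Plan of the paper

Section 2 fixes the notation. Sections 3–5 construct profiles for the limit problem $s=1$, in a form which is stable under perturbation. Section 6 proves Theorem 1.3, and Section 7 proves Theorem 1.2.

## 2. Preliminaries

### 2.1. Notations

- We put $J=J_p$, $m=(p-2)/2$, $\varepsilon=p(1-s)$ and $\rho(y)=(1+|y|^2)^{1/2}$. Throughout, $\varepsilon\le1/4$ and $3/4\le\gamma\le1$.
- $A\approx B$ means $C^{-1}A\le B\le CA$.
- $\mathbb E$ denotes the mean over $\omega\in S^{N-1}$.
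- A map is *equivariant* if it has the form $(g(r),f(r)y/r)$ with $r=|y|$.
- Auxiliary letters from Sections 3–5 are reused in Sections 6 and 7.

Let $\Lambda V=y\cdot\nabla V-\gamma V$ and $c_\varepsilon=2N\varepsilon/|S^{N-1}|$. Let $d_zv=(v(\cdot+z)-v)/|z|$, with $L^2$ adjoint $d_z^*$. The measure $d\mathfrak m=\frac12c_\varepsilon|z|^{\varepsilon-N}dz$ satisfies $\mathfrak m(B_r)=Nr^\varepsilon$. Define
$$\mathcal N_\varepsilon V=c_\varepsilon\,P.V.\!\int\frac{J(V(y')-V(y))}{|y-y'|^{N+sp}}dy'=-\int d_z^*J(d_zV)\,d\mathfrak m,\qquad \mathcal N_0V=N\,\mathbb E\,\partial_\omega J(\partial_\omega V).$$
If $R^\theta=\theta(T-t)/c_\varepsilon$, then $R^\gamma V(x/R)$ solves (1.1) with $a\equiv0$ exactly when
$$\Lambda V=\mathcal N_\varepsilon V. \tag{2.1}$$

### 2.2. Function spaces

Let $k=N+4$ and $\phi_j=\rho^{2j-5/2-N}$. We denote by $\mathcal H$ the Hilbert space of equivariant maps with norm
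$$\|v\|_{\mathcal H}^2=\sum_{j\le k}\int\phi_j|D^jv|^2\,dy.$$
Equivariant $C_c^\infty$ maps are dense in $\mathcal H$. Sobolev's inequality on dyadic shells gives
$$|D^jv|\le C\rho^{5/4-j}\|v\|_{\mathcal H}\qquad(j\le3). \tag{2.2}$$
The class $\mathcal P(M,\gamma)$ consists of the smooth equivariant maps $U$ with
$$|D^jU|\le M\rho^{\gamma-j}\quad(j\le k+3),\qquad |U(y)-U(y')|\ge M^{-1}|y-y'|(\rho(y)+\rho(y'))^{\gamma-1}.$$

### 2.3. Auxiliary Results

**Lemma 2.1.** *Variational solutions exist, are unique, and depend continuously on $u_0$ in $L^2$. They satisfy $\partial_tu\in L^2$. At almost every time, (1.1) can be tested with any map of finite energy vanishing outside $\Omega$. If $|u_0|\le1$, then $|u|\le1$.*

*Proof.* The functional $\mathcal F$ is convex and lower semicontinuous. Its gradient flow [6, Chapter III] is a contraction semigroup with $\partial_tu\in L^2$ and $-\partial_tu\in\partial\mathcal F(u)$. It is therefore a variational solution, and using it as comparison map gives uniqueness. The weak form holds because $\mathcal F$ is differentiable along directions of finite energy. For the last claim, test with $u-\pi(u)$, where $\pi$ is the projection onto the unit ball. ∎

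We also use the following consequence of Moser's product and composition estimates [29, Chapter 13].

**Lemma 2.2.** *Let $B$ be a ball and $j>N/2$. Suppose $\Phi(x,v)$ has bounded derivatives, up to order $j$ in $x$ and $j+2$ in $v$, on $B\times\{|v|\le c\}$. For $v,w\in H^j(B)$ bounded by $c$,*
$$\|\Phi(\cdot,v)-\Phi(\cdot,w)\|_{H^j}\le C\|v-w\|_{H^j}+C\|v-w\|_\infty(\|v\|_{H^j}+\|w\|_{H^j}).$$
*If $\partial_v\Phi(x,0)=0$, the first term gains a factor $\|v\|_\infty+\|w\|_\infty$.*

## 3. The limit profile equation

Sections 3–5 prove the following statement.

**Proposition 3.1.** *Let $p>5$ and $N\ge N_0(p)$. There are $M$ and $\gamma_*<1$ with the following property. For every finite-dimensional space $E$ of equivariant $C_c^\infty$ maps, there are an open ball $B_E\subset E$ centred at $0$ and a set $\mathcal Z$ of triples $(\gamma,U,h)$, compact in $\mathbb R\times C^\infty_{\rm loc}\times E$, such that:*

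1. *$\gamma\le\gamma_*$, $U\in\mathcal P(M,\gamma)$ and $\Lambda U-\mathcal N_0U=h$ on $\mathcal Z$;*
2. *every continuous map $\mathcal T:\mathcal Z\to B_E$ satisfies $\mathcal T(\gamma,U,h)=h$ at some point.*

### 3.1. Radial form

Identify an equivariant map with the curve $U=(g,f)$, and put $\lambda=f/r$ and $\mu=|U'|$. If $\omega_1$ is the radial component of $\omega$, then $|DU\omega|^2=S:=\mu^2\omega_1^2+\lambda^2(1-\omega_1^2)$. The radial and tangential diffusivities are $b_i=N\mathbb E(\omega_i^2S^m)$, $i=1,2$. Set
$$\vartheta=\frac{b_2}{b_1},\quad b=\frac{b_1}{\lambda^{p-2}},\quad e=\frac{\mu\partial_\mu b_1}{b_1},\quad e_2=\frac{\mu\partial_\mu b_2}{b_2},\quad\kappa=\frac{\lambda\partial_\lambda b_1}{b_1}=p-2-e.$$
We have $0\le e_2\le e\le p-2$. Indeed, $e$ and $e_2$ are means of the increasing function $2m\mu^2\omega_1^2/S$ of $\omega_1^2$, with weights $\omega_1^2S^m$ and $(1-\omega_1^2)S^m$.

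Integration by parts along rotations of the $(\omega_1,\omega_2)$-plane gives $b_1-b_2=2mN(\mu^2-\lambda^2)\mathbb E(\omega_1^2\omega_2^2S^{m-1})$. Hence
$$(N-1)(1-\vartheta)=\kappa\Big(\frac{\mu^2}{\lambda^2}-1\Big),\qquad\frac1\vartheta-1=e_2\Big(1-\frac{\lambda^2}{\mu^2}\Big). \tag{3.1}$$
Let $x=(\mu^2/\lambda^2-1)/N$. The moments of $\sqrt N\omega_1$ are bounded in $N$, so uniformly in $N$,
$$b=1+\frac{3mN}{N+2}x+O(x^2)\ \text{ if }x\le1,\qquad e\le\frac{C\mu^2}{N\lambda^2}\ \text{ always}. \tag{3.2}$$
For fixed $N$, we also have $b_i\approx(\mu+\lambda)^{p-2}$ and $\kappa\le C\lambda^2/(\lambda^2+\mu^2)$.

A dot denotes $d/d\tau$, where $\tau=\log r$. With $\sigma=b_1U'$, $\Sigma=\sigma/r$ and $H=r^2/b_1$, the equation $\Lambda U=\mathcal N_0U$ becomes
$$\dot U=H\Sigma,\qquad\dot\Sigma=(H-N)\Sigma-\gamma U+(N-1)\frac\vartheta H\,(0,f). \tag{3.3}$$
Introduce
$$Y=\frac{r^2}{\lambda^{p-2}}=bH,\quad\zeta=\frac{f'}\lambda,\quad\eta=\frac{g'}\lambda,\quad\xi=\frac g{\Sigma_1},\quad P=\frac{\dot\sigma_1}{\sigma_1}=H-N+1-\gamma\xi.$$
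By (3.1) and (3.3),
$$\dot Y=2Y\big(1-m(\zeta-1)\big),\qquad\dot\xi=H-(H-N)\xi+\gamma\xi^2, \tag{3.4}$$
$$(b\eta)^{\cdot}=b\eta\big(P-(p-1)(\zeta-1)\big), \tag{3.5}$$
$$\frac{(b\zeta)^{\cdot}}b=\big(H-N+1-(p-1)\zeta\big)(\zeta-1)+(1-\gamma)H-\kappa(\zeta^2-1+\eta^2). \tag{3.6}$$
The chain rule gives
$$(1+e)\frac{\dot b_1}{b_1}=e\,\frac{\sigma\cdot\dot\sigma}{|\sigma|^2}+\kappa(\zeta-1). \tag{3.7}$$

### 3.2. Solutions which are regular at the origin

We prescribe $g(0)=-A\le0$ and $\lambda(0)=1$. Write $g=G(x)$ and $\lambda=L(x)$, now with $x=r^2$. The equation takes the form $x\partial_x(G',L')=\Phi(x,G,L,G',L')$ with $\Phi$ smooth. The condition $\Phi=0$ at $x=0$ reads
$$2NG'(0)=\gamma A,\qquad(2N+4+12m)L'(0)=1-\gamma-8mG'(0)^2. \tag{3.8}$$
At this point the Jacobian of $\Phi$ in $(G',L')$ is triangular, with eigenvalues $-N/2$ and $-(N+2)/2$.

Apply the unstable manifold theorem to $(x,(G+A)/x,(L-1)/x,G',L')$ in the time $\log x$. It gives a unique smooth local solution, depending smoothly on $(A,\gamma)$. The same holds with a forcing term $h\in E$ as an additional parameter. Without forcing, $g/A$ and hence $\xi$ extend continuously to $A=0$.

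For a small $\delta=\delta(p)$, we use the parameter rectangle
$$0\le A\le A_1:=\sqrt{\delta N},\qquad\gamma_1:=1-\delta/\sqrt N\le\gamma\le1. \tag{3.9}$$
Until the end of Section 4, constants depend only on $p$.

**Lemma 3.2.** *If $\delta$ is small and $N\ge N_0(p,\delta)$, the solution exists until $Y=N-10\sqrt N$, and $|\zeta-1|\le C\delta$ up to that time. At that time,*
$$|\gamma\xi+10\sqrt N|\le\sqrt N,\qquad\eta^2\approx A^2/\sqrt N,\qquad-CA^2/N\le b\zeta-1\le C\delta.$$

*Proof.* Put $\Delta=N-Y$. By (3.8), the bounds
$$|\zeta-1|\le\frac{\delta^{1/2}Y}{\sqrt N\Delta},\qquad\eta^2\le\frac{\delta^{1/2}Y}\Delta \tag{3.10}$$
hold near $r=0$. We improve them on any initial interval where they hold and $\Delta\ge10\sqrt N$. On such an interval, (3.2) and (3.4) give $b=1+O(\delta^{1/2}N^{-1/2})$, $\dot Y=2Y(1+O(\delta^{1/2}\sqrt N/\Delta))$ and $\lambda\approx1$.

The function $\pi=\gamma\xi+\Delta$ vanishes at $r=0$ and satisfies
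$$\dot\pi=\gamma H-\dot Y+(\pi-\Delta)(\pi+Y-H).$$
When $|\pi|=\sqrt N$, the last term has the sign of $-\pi$ and modulus at least $4N$, whereas $|\gamma H-\dot Y|\le2N$. Thus $|\pi|\le\sqrt N$. It follows that
$$\frac{d\log|g/A|}{dY}=\frac H{\xi\dot Y}=-\frac1{2\Delta}+O\Big(\frac{\sqrt N}{\Delta^2}\Big).$$
Therefore $|g|\approx A\sqrt{\Delta/N}$. Since $\eta=Hg/(\xi r\lambda)$, we obtain $\eta^2\approx A^2Y/(N\Delta)$.

Next let $l=b\zeta-1$. By (3.2), $\zeta-1=l+O((|l|+\eta^2)/N)$. So (3.6) has the form
$$\dot l=-\tilde\Delta\,l+(1-\gamma)Y+O(\eta^2),\qquad\tilde\Delta\ge\Delta/2.$$
As $Y/\Delta$ increases, comparison yields
$$-\frac{CA^2Y}{N^{3/2}\Delta}\le l\le\frac{C\delta Y}{\sqrt N\Delta}.$$
This improves (3.10) and proves the lemma. ∎

## 4. The transition layer

We rescale the region $Y-N=O(\sqrt N)$ by
$$\Theta=\frac{Y-N}{\sqrt{2N}},\quad z=\frac\xi{\sqrt{2N}},\quad\ell=m(b\zeta-1),\quad w=\Big(\frac{6m}{\sqrt{2N}}\Big)^{1/2}b\eta,\quad c=m(1-\gamma)\sqrt{N/2}.$$
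Let $dt=\sqrt{2N}\,d\tau$, with $t=t_1:=-5\sqrt2$ at the final time of Lemma 3.2. By (3.2), $(H-N)/\sqrt{2N}=\Theta-w^2/2+o(1)$. Hence, as $N\to\infty$, the system (3.4)–(3.6) converges uniformly on bounded sets to
$$\Theta'=1-\ell,\qquad z'=\tfrac12-hz+z^2,\qquad w'=(h-z)w,\qquad\ell'=h\ell+c-\beta w^2, \tag{4.1}$$
where $h=\Theta-w^2/2$ and $\beta=(p-2)/6$. The condition $p>5$ means $\beta>1/2$.

**Lemma 4.1.** *Let $\beta>1/2$. There is $Q_0>0$ such that, for $0\le c\le1$, no solution of (4.1) on a half-line $[t_0,\infty)$ has all of the following properties:*

- *$z>0$, and $\ell$ is bounded below;*
- *$z(t_0)<1$, $|\ell(t_0)|\le1$ and $\Theta(t_0)\ge Q_0$;*
- *either $w>0$, or else $w\equiv0$, $c>0$ and $\ell(t_0)\ge0$.*

*Proof.* Suppose such a solution exists.

*Step 1: $K:=z\ell+c\ge0$.* We have $K'=\ell/2+zK-\beta zw^2$. If $K$ is ever negative, then $K'\le zK$ from then on. Since $\ell$ is bounded below, this gives $z\ge c_1\exp\int z$ with $c_1>0$, which forces finite time blow-up.

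In Steps 2 and 3 assume $w>0$. Put $G=zw$, $v=(w^2/z)^{1/3}$, $u=h-z$ and $j=uz$. Then $z=G^{2/3}/v$, $w=vG^{1/3}$, and
$$G'=\frac w2,\qquad z'=\frac12-j,\qquad\frac{v'}v=\frac{j-1/6}z,\qquad u'=\frac12-\ell+(1-v^3)j.$$
Since $\beta>1/2$, we can fix $v_1\in(0,1)$ with
$$1-\beta v_1^3-v_1/2<0. \tag{4.2}$$

*Step 2: there is $G_0(\beta)\ge1$ such that $v'>0$ whenever $v=v_1$ and $G\ge G_0$.* Fix $v_2\in(v_1,1)$ and $j_0=3/(1-v_2^3)$. In the region $\{z\ge1,\ v\le v_2,\ j\le-j_0\}$, Step 1 gives $\ell\ge-1$, and so
$$z'\ge|j|,\qquad|u|'\ge\tfrac12(1-v_2^3)|j|.$$
The region is thus invariant, and $|j|'\ge c_1|j|^{3/2}$ in it. Our global solution never enters it.

If the claim fails, there are solutions and times with $v=v_1$, $-j_0<j\le1/6$ and $z\to\infty$. In the fast time $d\mathsf t=z\,dt$,
$$\frac{dj}{d\mathsf t}=\frac12-\ell+(1-v^3)j+\frac{j(1/2-j)}{z^2},\qquad\frac{d\ell}{d\mathsf t}=\Big(1+\frac j{z^2}\Big)\ell+\frac cz-\beta v^3.$$
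While $j$ and $\mathsf t$ are bounded, $v$ and $z$ change by $o(1)$. If the initial values of $\ell$ are unbounded, $j$ quickly reaches $-j_0$, which is excluded. Otherwise a subsequence converges to a solution of
$$\frac{dj}{d\mathsf t}=\frac12-\ell+(1-v_1^3)j,\qquad\frac{d\ell}{d\mathsf t}=\ell-\beta v_1^3,$$
with $\ell\ge0$ and $j\ge-j_0$ for all $\mathsf t\ge0$. The second equation forces $\ell\ge\beta v_1^3$. By (4.2), $\frac12-\beta v_1^3+\frac16(1-v_1^3)<0$. Since $j(0)\le1/6$, we get $j\to-\infty$, a contradiction.

*Step 3: $v\le v_1$ whenever $G\ge G_0$.* Otherwise Step 2 gives $v>v_1$ at all later times, and so $G,w\to\infty$. The function $n=\ell/v$ satisfies
$$n'=z\Big[n-v^2\Big(\beta-\frac c{w^2}-\frac n{6G^{4/3}}\Big)\Big].$$
Let $0<\beta'<\beta$. If $n\le\beta'v_1^2$ at a sufficiently late time, then $n'\le-\frac12(\beta-\beta')zv^2$ from then on, and $\ell\to-\infty$. Hence $\liminf\ell\ge\beta v_1^3$. Now
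$$\big(\Theta-\tfrac32G^{2/3}\big)'=1-\ell-\tfrac v2$$
is eventually below a negative constant, by (4.2). Therefore
$$\frac{w'}w=\Theta-G^{2/3}\Big(\frac1v+\frac{v^2}2\Big)\le\Theta-\tfrac32G^{2/3}\to-\infty.$$
This contradicts $w\to\infty$.

*Step 4: $z$ reaches $1$.* Suppose $z<1$ forever. If $w>0$, then $G'\ge G/2$, and Step 3 gives $z=G^{2/3}/v\to\infty$. If $w\equiv0$, then $\ell>0$ and $(z\ell)'\ge z\ell/2$. Thus $\ell\to\infty$, $h\to-\infty$, and eventually $z'\ge1/2$. Both cases are contradictory.

*Step 5: conclusion.* Let $t_*$ be the first time with $z=1$. There $w=G\le G_0$ by Step 3, and $h\le3/2$ because $z'\ge0$. So $\Theta(t_*)\le C$. On the other hand,
$$(\Theta+2z\ell+2\beta z^2w^2)'=1+2zK\ge0.$$
Hence $\ell_*:=\ell(t_*)\ge Q_0/2-C$.

Let $\mathsf g''=h\mathsf g'-\mathsf g/2$, with $\mathsf g(t_*)=2$ and $\mathsf g'(t_*)=1$. Then $z=\mathsf g/(2\mathsf g')$, $w=w(t_*)\mathsf g'$, and $\mathsf g'>0$ forever. Moreover,
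$$(\ell/\mathsf g')'=(K-\beta w^2)/\mathsf g'\ge-C\mathsf g'.$$
On $[t_*,t_*+2]$, as long as $\ell\ge0$, we have $h\le C$ and $\mathsf g'\le C$. For large $Q_0$ it follows that $\ell\ge\ell_*\mathsf g'/2$ on the whole interval. With $x=\mathsf g-2$, this gives $h\le C-\ell_*x/2$. Integrating $\mathsf g''\le(C-\ell_*x/2)x'-1$, we find
$$\mathsf g'(t_*+2)\le1+C^2/\ell_*-2<0,$$
a contradiction. ∎

**Lemma 4.2.** *For small $\delta$ and $N\ge N_0(p,\delta)$, the following hold on the rectangle (3.9).*

1. *The solution exists up to a radius $r_0$ depending continuously on $(A,\gamma)$, and $|\zeta-1|\le\delta^{1/2}$ on $(0,r_0]$. At $r_0$ we have $1<\xi<\sqrt{2N}$ and $H\ge N+3\sqrt{2N}$.*
2. *If $A=A_1$, or if $A>0$ and $\gamma=\gamma_1$, then $f'$ and $g'$ cannot both remain positive on $[r_0,\infty)$.*

*Proof.* By Lemma 3.2, at $t_1$ we have $|z-t_1|\le1$ and $|\ell|+w^2+c\le C\delta$.

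Consider first (4.1) with $\ell=w=c=0$, so that $z'=\frac12-tz+z^2$. The function $t/2$ is a supersolution, so $z\le t/2$. Also $z'\ge\frac12-t^2/4$ always, and $z'\ge\frac12$ when $z\le0\le t$. Thus $z$ becomes positive, and afterwards $z'\le\frac12-tz/2$. We can therefore fix $t_0\ge Q_0+4$ such that $z(t_0)$ lies in a compact subset of $(0,1)$ for all the initial values above. Continuous dependence proves (1), with $r_0$ corresponding to $t_0$.

If (2) fails along a sequence $N\to\infty$, we obtain a limit solution of (4.1) with $z>0$ and $\ell\ge-m$ for $t\ge t_0$. By Lemma 3.2, it has the last two properties listed in Lemma 4.1.

It remains to see that this solution is global. The lower bound on $\ell$ bounds $h$ from above on finite intervals, and hence bounds $w$, $\ell$ and $\Theta$ there. So only $z$ can blow up. Replace $(z,w)$ by $(2z\hat w,\hat w)$, where $\hat w=w/w(t_0)$. In these variables the systems are regular across $\hat w=0$, and the limit equation is $\mathsf g''=h\mathsf g'-\mathsf g/2$ with $\mathsf g'=\hat w$. A blow-up of $z$ is a simple zero of $\mathsf g'$, so $g'$ would change sign for large $N$. Thus the limit is global, contrary to Lemma 4.1. ∎

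## 5. The shooting argument

Fix a small $\delta$ and a large $N$. Constants may now depend on $N$, except those written $C_p$.

Let $\alpha=p/(p-2)$. In the variable $X=r^{-\alpha}(U,\Sigma)$, the system (3.3) is autonomous. Its vector field is continuous on $\{f\ge0\}$ and $C^1$ on $\{f>0\}$. Consider the open cone
$$\mathcal R=\{0<\Sigma_1<g,\ \ 0<g\Sigma_2<f\Sigma_1\}.$$
By Lemma 4.2, $X(r_0)\in\mathcal R$ when $A>0$. In $\mathcal R$, the functions $f$, $g$ and $g/f$ increase, and $|\Sigma|\le|U|$. Put $n=r^{-\alpha}|U|$. Then
$$H\ge c\,n^{-(p-2)/(p-1)}\qquad\text{when }n\le1. \tag{5.1}$$
Orbits are bounded while they stay in $\mathcal R$, because $\tilde g=r^{-\alpha}g$ satisfies $\dot{\tilde g}\le C\tilde g^{1/(p-1)}-\alpha\tilde g$.

### 5.1. Classification of orbits

For $\mathcal W=f\Sigma_1-g\Sigma_2$ and $I=\mathcal W/\Sigma_1=f(1-\zeta\xi/H)$, we have
$$\dot{\mathcal W}=(H-N)\mathcal W-(N-1)\frac{\vartheta fg}H,\qquad\dot I=\gamma\xi I-(N-1)\frac{\vartheta\xi f}H. \tag{5.2}$$
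No orbit leaves $\mathcal R$ through $\xi=1$, by (3.4). We sort the pairs $(X,\gamma)\in\mathcal R\times[\gamma_1,1]$ whose orbits leave $\mathcal R$ according to the exit point:
$$E_+:\ \mathcal W=0<\Sigma_2,\qquad E_-:\ \Sigma_2=0<\Sigma_1,\qquad E_0:\ \Sigma=0.$$

**Lemma 5.1.** *The sets $E_+$, $E_-$ and $E_*=E_+\cup E_-\cup E_0$ are relatively open.*

*Proof.* At exits of type $E_+$ or $E_0$, (5.2) gives $\dot{\mathcal W}<0$. It suffices to show that
$$\dot\Sigma_2=f\big((N-1)b_2r^{-2}-\gamma\big)$$
does not vanish at an exit of type $E_-$. If it did, then $P\le(N-1)(\vartheta/\gamma-1)$. Since $\zeta=0$ and $e_2\le e$,
$$\frac{\dot b_2}{b_2}=e_2\frac{P+\kappa}{1+e}-(p-2-e_2)\le e_2P_+.$$
If $P>0$, then $\vartheta>\gamma$. In that case (3.1) and (3.2) give $P\le C_p\delta\sqrt N$ and $e_2\le C_p\delta/\sqrt N$; for the latter, distinguish $\mu\le2\lambda$ from $\mu>2\lambda$. So in all cases $\dot b_2/b_2<2$. Then $\ddot\Sigma_2<0$, which is incompatible with $\Sigma_2>0$ just before the exit. ∎

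**Lemma 5.2.** *For small $k_0>0$, an orbit which enters*
$$\mathcal U=\{X\in\mathcal R:\ f<k_0g,\ \ 2r\mu>g,\ \ \Sigma\cdot\dot\Sigma>0\}$$
*remains in $\mathcal U$ as long as it remains in $\mathcal R$. In particular, it is not of type $E_0$.*

*Proof.* With $\nu=U'/\mu$,
$$\nu\cdot\dot\Sigma=r\mu-N|\Sigma|-\gamma U\cdot\nu+(N-1)\vartheta\nu_2\frac fH,\qquad\frac fH=\frac\lambda\mu|\Sigma|. \tag{5.3}$$
In the closure of $\mathcal U$ in $\mathcal R$ we have $\nu_2\le k_0$ and $\lambda\le2k_0\mu$. So (5.3) is negative if $2r\mu=g$, and this face is not reached. The ratio $f/g$ decreases.

Suppose finally that $\Sigma\cdot\dot\Sigma=0$. Then (5.3) gives $H\ge1$. Moreover $(1+e)\dot\mu/\mu=1-\kappa(\zeta-1)\ge1/2$, and hence $(b_2\lambda/r)^{\cdot}\ge-pb_2\lambda/r$. Differentiating (3.3), we get
$$(\Sigma\cdot\dot\Sigma)^{\cdot}\ge|\Sigma|r\dot\mu+(N-1)\Sigma_2(b_2\lambda/r)^{\cdot}\ge|\Sigma|^2\Big(\frac H{2p}-2Npk_0\Big)>0.\qquad∎$$

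Let $S_+$ consist of the pairs whose orbits stay in $\mathcal R$ and enter $\mathcal U$. Let $S_0$ consist of those whose orbits stay in $\mathcal R$ and never enter $\mathcal U$. The profiles we seek lie in $S_0$.

**Lemma 5.3.** *Let $\xi_1=(p-1)/(p-2)$. There is $n_1>0$ such that no point of $\mathcal R$ with $n\le n_1$ and $\xi\le\xi_1$ belongs to $E_0\cup S_0$.*

*Proof.* Fix $H_1$ large. While $H\ge H_1$, the bound $\xi\le\xi_1$ persists by (3.4), which excludes an exit of type $E_0$. Also $\dot g/g=H/\xi>\alpha+1$. Since orbits are bounded, either the orbit is of type $E_\pm$, or $H$ comes down to $H_1$. At the first such time $n\approx1$. Furthermore $r^{-\alpha}I\le n_1$, by (5.2) and $\xi_1<\alpha$.

If $f<k_0g$ at that time, then $r\mu\ge H_1g/2$ and $|U|\le4|\Sigma|$, so $X\in\mathcal U$ by (5.3).

Otherwise $X$ lies in a fixed compact subset of $\{f>0\}$. For a fixed short time we then have $1\le\xi\le2$ and $(r^{-\alpha}I)^{\cdot}\le Cr^{-\alpha}I-c$. If $n_1$ is small, the orbit leaves $\mathcal R$ within this time, with $\Sigma_1>0$. ∎

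**Lemma 5.4.** *For orbits in $S_0$, the function $r^{-\gamma}U$ converges to a vector with positive entries, and all its $\tau$-derivatives tend to zero. The convergence is locally uniform on $S_0$.*

*Proof. Step 1: $n\to0$.* Suppose $f/g$ decreases to a positive limit. Time translates of the orbit converge, along subsequences, to solutions with $\mathcal W\equiv0$. By (5.2), these have $fg\equiv0$, and hence $U\equiv0$.

Suppose instead that $f/g\to0$. Since $H\ge c$, (5.3) is negative at all late times with $2r\mu\le g$. The orbit avoids $\mathcal U$, so $|\Sigma|$ is eventually nonincreasing. Thus $|U|\le Cr^{p/(p-1)}$, and again $n\to0$.

*Step 2: a uniform bound.* Let $D=rU'-\gamma U$ and $d=|D|/|U|$. From (3.3) and (3.7),
$$\dot D=H\Big(\mathrm{Id}-\frac e{1+e}\nu\otimes\nu\Big)D+O(|D|+|U|),\qquad\dot d\ge\Big(\frac Hp-C-d\Big)d-C. \tag{5.4}$$
We claim that there is $n_2>0$ such that $d<1/(p-2)$ at all points of $S_0$ with $n\le n_2$.

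Suppose $d\ge1/(p-2)$ at a point with $n$ very small, and fix a large $L$. As long as $n$ has grown only by a factor depending on $L$, (5.1) makes $H$ as large as we wish. By (5.4), $d$ reaches $L$ within unit time, while $|U|$ grows at most by the factor $e^{L+1}$. After that $d\ge L$ persists. Consequently
$$\frac{\dot g}g\ge\frac{r\mu}{|U|}\ge L-1,\qquad\dot\Sigma_1=\Big(1-\frac NH\Big)\dot g-\gamma g\ge\Big(1-\frac2L\Big)\dot g.$$
When $g$ has grown by a further factor $L$, we have $\xi\le\xi_1$, and still $n\le n_1$. This contradicts Lemma 5.3 and proves the claim.

*Step 3: convergence.* Once $n<n_2$, the claim gives $\dot n\le-n/(p-2)$. So $H$ is bounded below by a growing exponential. By (5.4), $d(\tau)\le C/\inf_{\tau'\ge\tau}H(\tau')$, since otherwise $d$ would increase beyond $1/(p-2)$. Hence $r^{-\gamma}U$ converges to some $(g_\infty,f_\infty)\ne0$.

It follows that $H\approx r^{\theta_0}$, where $\theta_0=2+(1-\gamma)(p-2)$, and that $U=r^\gamma(g_\infty,f_\infty)+O(r^{\gamma-2})$. Both limits are positive, because $f$ and $g$ are positive and increasing. The time needed to reach $\{n<n_2\}$ is locally bounded on $S_0$, so all of this is locally uniform.

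*Step 4: derivatives.* Put $\tilde U=r^{-\gamma}U$ and $Z=\dot{\tilde U}$. The first equation in (5.4) reads
$$r^{-\theta_0}\dot Z=\mathbf M(\tilde U,Z)Z+r^{-\theta_0}\mathbf R(\tilde U,Z),$$
with $\mathbf M,\mathbf R$ smooth and $\mathbf M$ positive definite. Let $Z_j=\partial_\tau^jZ$, and suppose the lower derivatives are bounded. Then $r^{-\theta_0}\dot Z_j=(\mathbf M+o(1))Z_j+O(1)$. A large value of $|Z_j|$ at a late time would force growth like $\exp(cr^{\theta_0})$, whereas the equation bounds $Z_j$ by a power of $r$. So every $Z_j$ is bounded, and tends to zero by interpolation. ∎

### 5.2. The sides of the rectangle

For $A>0$, we assign to $(A,\gamma)$ the type of $(X(r_0),\gamma)$.

**Lemma 5.5.** *If $A>0$ and $\gamma=1$, the type is $E_-$ or $S_+$.*

*Proof.* By (3.8), $\zeta<1$ and $P>0$ near $r=0$. We show that both inequalities persist while $\zeta\ge0$. For $0\le\zeta\le1$, (3.1) and (3.3) give
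$$\dot\sigma_2\le b_1\lambda\big[(N+2p-H)(1-\zeta)-\kappa\eta^2\big]. \tag{5.5}$$
If $\zeta=1$ and $P\ge0$, then $\dot\sigma_2<0$, and (3.7) gives
$$\dot\zeta=\Big(1-\frac{e\nu_2^2}{1+e}\Big)\frac{\dot\sigma_2}{\sigma_2}-\frac{e\nu_1^2}{1+e}P<0.$$
If $P=0$ and $\zeta\le1$, then by (3.2), (3.7) and (5.5),
$$\dot P=N-1-H\frac{\dot b_1}{b_1}\ge N-1-C_p(N+2p-H)_+(1-\zeta).$$
This is positive for $r\le r_0$, because $1-\zeta\le\delta^{1/2}$. It is positive for $r\ge r_0$, because then $H=N-1+\xi\ge N$.

Thus $\sigma_1$ increases and $\zeta\xi<H$, which excludes $E_0$ and $E_+$. For an orbit in $S_0$, Lemma 5.4 and (5.5) would give $\dot\sigma_2\le-c$ for large $r$, contrary to $\sigma_2>0$. ∎

**Lemma 5.6.** *There is $A_0\in(0,A_1)$ such that no point with $A=A_0$ has type $E_0$ or $S_0$, and $(A_0,\gamma_1)$ has type $E_+$.*

*Proof.* For $(A,\gamma)=(0,1)$ we have $f=r$ and $H=r^2$. By Lemma 4.2 and (3.4), $\xi$ stays in $(1,\sqrt{2N})$ and tends to $1$. Also $n\to0$. By continuity, Lemma 5.3 applies to all nearby parameters with $A>0$.

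Now let $A=0$ and $\gamma<1$. Then $\zeta>1$, by (3.8) and (3.6). We claim that $I$ vanishes at a finite time. The zero is simple by (5.2), so all nearby parameters with $A>0$ then have type $E_+$. The lemma follows by compactness.

While $I>0$ and $r\ge r_0$, we have $1<\xi<H\le Y$ and $1<b\zeta<Y$, and $\dot Y\le2Y$. So if the claim fails, the solution is global. Here $e$ is a function of $\zeta$. Define $\Phi(\zeta)$ by $\Phi'=(1+e)/(\zeta-1)$ and $\Phi(2)=0$. From (3.6) and (3.4),
$$\Phi(\zeta)^{\cdot}\ge H-N-3p\zeta,\qquad\Big(\log\xi-\frac1\xi\Big)^{\cdot}\ge N-H+\gamma\xi+\frac N\xi,\qquad(\log Y)^{\cdot}=p-(p-2)\zeta.$$
Set $\Psi=\Phi(\zeta)+\log\xi-1/\xi-6\log Y$. If $N\ge36p^2$, then
$$\dot\Psi\ge\gamma\xi+N/\xi+\zeta-6p\ge\tfrac12(\xi+\zeta).$$
But $\Psi\le(p+1)\log(\xi+\zeta)$. So $\Psi$ blows up in finite time, a contradiction. ∎

### 5.3. Proof of Proposition 3.1

Work in the metric space $\mathcal R\times[\gamma_1,1]$. Let $S_*$ be the open set of pairs whose orbits enter $\mathcal U$ before leaving $\mathcal R$. Define the continuous map
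$$\mathcal M=\big(\operatorname{dist}(\cdot,E_+^c)-\operatorname{dist}(\cdot,E_-^c),\ \ \operatorname{dist}(\cdot,S_*^c)-\operatorname{dist}(\cdot,E_*^c)\big).$$
Its first component is positive on $E_+$, negative on $E_-$, and zero elsewhere. Its second component is positive on $S_+$, negative on $E_0$, and zero on $S_0$. So its zero set is exactly $S_0$.

Consider $\mathcal M(X(r_0),\gamma)$ on $[A_0,A_1]\times[\gamma_1,1]$.

- On the sides $A=A_0$ and $\gamma=1$, it avoids $\{0\}\times(-\infty,0]$, by Lemmas 5.5 and 5.6.
- On the other two sides, it avoids $\{0\}\times[0,\infty)$, by Lemma 4.2.
- These two arcs meet at $(A_0,\gamma_1)$, of type $E_+$, and at $(A_1,1)$, of type $E_-$.

The Brouwer degree is therefore $\pm1$. The zero set $Z_0$ is a compact subset of the open rectangle. Choose $\gamma_*<1$ larger than all values of $\gamma$ on $Z_0$.

By Lemma 5.4, the profiles given by $Z_0$ satisfy the upper bounds in the definition of $\mathcal P$ uniformly, and $f'\ge c\rho^{\gamma-1}$. The lower bound follows from
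$$|U(r\omega)-U(r'\omega')|^2\ge(f(r)-f(r'))^2+f(r)f(r')|\omega-\omega'|^2.$$
We fix $M$ so that these bounds hold with room to spare.

Given $E$, choose $r_1\ge\max r_0$ beyond the supports of its elements. Choose a neighbourhood $O$ of $Z_0$ such that, for parameters in $\overline O$, the orbits stay in $\mathcal R$ from $r_0$ to $r_1$. Moving the radius from $r_0$ to $r_1$ is a homotopy which preserves the zero set. Hence $\mathcal M(X(r_1),\gamma)$ has degree $\pm1$ on $O$.

For $h$ in a small closed ball $\overline{B_E}$, let $X_h$ be the solution with forcing $h$. Let $\mathcal Z$ be the set of triples given by the zeros of $\mathcal M(X_h(r_1),\gamma)$ in $\overline O\times\overline{B_E}$. As the ball shrinks, these zeros approach $Z_0\times\{0\}$. Continuous dependence and the local uniformity in Lemma 5.4 then give (1).

For (2), extend $\mathcal T$ continuously to $\overline O\times\overline{B_E}$, with values in $B_E$. The map
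$$(A,\gamma,h)\mapsto\big(\mathcal M(X_h(r_1),\gamma),\ h-\mathcal T\big)$$
is homotopic to $(\mathcal M(X(r_1),\gamma),h)$ without zeros on the boundary. It therefore has a zero. ∎

## 6. The nonlocal profile

We now perturb the profiles of Proposition 3.1. At first we restrict $\mathfrak m$ to $\{|z|>\kappa\}$, where $0<\kappa^\varepsilon\le\varepsilon$. Constants depend only on $p$, $N$ and $M$.

Fix $U\in\mathcal P(M,\gamma)$. Let $\psi(y,z)=\psi_0(|z|/\rho(y))$, where $\psi_0$ is a smooth cutoff equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. Split the truncated operator as $\mathcal N^{\rm near}+\mathcal N^{\rm far}$, and define the near part and its linearization by
$$\mathcal N^{\rm near}V=-\int d_z^*\big(\psi J(d_zV)\big)d\mathfrak m,\qquad\mathcal Lv=-\int d_z^*\big(\psi\,DJ(d_zU)\,d_zv\big)d\mathfrak m.$$
Put $\mathsf b=\rho^{(\gamma-1)(p-2)}$. For $|z|\le\rho/2$, the matrix $DJ(d_zU)$ is bounded below by $c\mathsf b$, and its $j$-th derivatives are $O(\mathsf b\rho^{-j})$. Define
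$$[v]^2=\sum_{j\le k}\iint_{|z|\le\rho/2}\mathsf b\,\phi_j|d_zD^jv|^2dy\,d\mathfrak m,\qquad|v|_*=\sup\rho^{-\gamma}(|v|+\rho|Dv|),$$
and $|||v|||=\|v\|_{\mathcal H}+[v]+|v|_*$. For a flux $G_z(y)$, define
$$\|G\|_\flat=\Big(\sum_{j\le k}\iint_{|z|\le\rho/4}\mathsf b^{-1}\phi_j|D^jG_z|^2dy\,d\mathfrak m\Big)^{1/2}+\sum_{j\le2}\sup_{|z|\le\rho/4}\rho^{j-1/4}|D^jG_z|.$$

**Lemma 6.1.** *There are $K>0$ and an orthogonal projection $\Pi$ of $\mathcal H$ onto a finite-dimensional space $E\subset C_c^\infty$, both depending only on $p,N,M$, with the following property. For small $\varepsilon$, the operator $B=\Lambda+K\Pi-\mathcal L$ is invertible on $\mathcal H$, and*
$$Bv=F+\int d_z^*(\psi G_z)\,d\mathfrak m\quad\Longrightarrow\quad|||v|||\le C\big(\|\rho F\|_{\mathcal H}+\|G\|_\flat\big).$$

*Proof.* For $v\in C_c^\infty$, integration by parts gives
$$\langle\Lambda v,v\rangle_{\mathcal H}=\sum_j\int\big(\tfrac54-\gamma+O(\rho^{-2})\big)\phi_j|D^jv|^2,$$
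$$-\langle\mathcal Lv,v\rangle_{\mathcal H}=\sum_j\iint D^j\big(\psi DJ(d_zU)d_zv\big)\cdot d_z(\phi_jD^jv)\,dy\,d\mathfrak m.$$
The principal term in the last integrand is at least $c\psi\mathsf b\phi_j|d_zD^jv|^2$. In every other term, either a derivative falls on $\psi DJ(d_zU)$ or the difference falls on $\phi_j$. We estimate these terms by Young's inequality, using $|d_zw|\le\int_0^1|Dw(\cdot+tz)|dt$ and $\mathfrak m(B_\rho)\le N\rho^\varepsilon$. On $\{\rho/8\le|z|\le\rho/2\}$ we bound $d_zw$ by the values of $w/\rho$. The result is
$$\langle(\Lambda-\mathcal L)v,v\rangle_{\mathcal H}\ge\tfrac14\|v\|_{\mathcal H}^2+c[v]^2-C\|\rho^{-1/2}v\|_{\mathcal H}^2.$$

Outside a large ball, the last term is absorbed by the first. Inside, let $\chi$ be a cutoff for that ball. For frequencies $|\xi|\ge\Xi\ge8$,
$$\int_{|z|\le1/\Xi}\frac{|e^{iz\cdot\xi}-1|^2}{|z|^2}d\mathfrak m\ge c\,\Xi^2(\Xi^{-\varepsilon}-\kappa^\varepsilon).$$
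For $\varepsilon$ small in terms of $\Xi$, Plancherel's theorem therefore gives
$$\|\chi v\|_{H^k}^2\le C\Xi^{-2}\big([v]^2+\|v\|_{\mathcal H}^2\big)+C_\Xi\|\chi v\|_{L^2}^2.$$
The map $v\mapsto\chi v$ is compact from $\mathcal H$ to $L^2$. So its norm is as small as we wish on the orthogonal complement of a suitable $E$. Choosing $\Xi$, $E$ and $K$ in this order, we obtain
$$\langle Bv,v\rangle_{\mathcal H}\ge c\big(\|v\|_{\mathcal H}^2+[v]^2\big). \tag{6.1}$$

The operator $-\Lambda$ generates a group of dilations on $\mathcal H$, with core $C_c^\infty$. The operator $\mathcal L$ is bounded because $\kappa>0$. Hence $-B$ generates a semigroup, which decays exponentially by (6.1). So $B$ is invertible. Pairing the equation with $v$ gives the bound for $\|v\|_{\mathcal H}+[v]$.

Let $A=\|\rho F\|_{\mathcal H}+\|G\|_\flat$. The equation and (2.2) now give $|\Lambda v|+\rho|D\Lambda v|\le CA\rho^{1/4}$. Since $\gamma\ge3/4$, integration along rays from the unit sphere gives $|v|_*\le CA$. ∎

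**Proof of Theorem 1.3.** We solve
$$Bv=(\mathcal N^{\rm near}U-\mathcal N_0U)+\mathcal N^{\rm far}(U+v)-\int d_z^*\big(\psi G_z(v)\big)d\mathfrak m, \tag{6.2}$$
where $G_z(v)=J(d_zU+d_zv)-J(d_zU)-DJ(d_zU)d_zv$. Let $|||v|||$ and $|||\tilde v|||$ be small. Below, $H^j_R$ is the $H^j$ norm, after rescaling to unit size, on a ball of radius $R/100$ whose centre has $\rho=R$.

*The first term.* With $\omega=z/|z|$, Taylor's formula gives
$$-d_z^*(\psi J(d_zU))=\psi\,\partial_\omega J(\partial_\omega U)+O(|z|\rho^{\gamma-3}).$$
Also $\int\psi\,d\mathfrak m=N+O(\varepsilon\rho^{1/2})$ and $\int_{B_\rho}|z|\,d\mathfrak m\le N\varepsilon\rho^{1+\varepsilon}$. Each derivative, up to order $k$, gains a factor $\rho^{-1}$. Thus
$$\|\rho(\mathcal N^{\rm near}U-\mathcal N_0U)\|_{\mathcal H}\le C\varepsilon.$$

*The second term.* We have $\mathcal N^{\rm far}V=\varepsilon\int J(V(y')-V(y))\mathcal K(y,y')\,dy'$. Put $\ell=\rho(y)+\rho(y')$. On the support of $\mathcal K$,
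$$|y-y'|\approx\ell,\qquad|U(y)-U(y')|\approx\ell^\gamma,\qquad|D_y^j\mathcal K|\le C\rho(y)^{-j}\ell^{-N-sp}.$$
Apply Lemma 2.2 for fixed $y'$, after dividing the argument of $J$ by $(R+\rho(y'))^\gamma$. Integration in $y'$ gives $\|\mathcal N^{\rm far}U\|_{H^k_R}\le C\varepsilon R^{\gamma-\theta}$ and
$$\|\mathcal N^{\rm far}(U+v)-\mathcal N^{\rm far}(U+\tilde v)\|_{H^k_R}\le C\varepsilon R^{-\theta}\Big(\|v-\tilde v\|_{H^k_R}+|v-\tilde v|_*\big(R^\gamma+\|v\|_{H^k_R}+\|\tilde v\|_{H^k_R}\big)\Big).$$
Sum over a covering by such balls, using $\theta\ge7/4$. It follows that $v\mapsto\rho\,\mathcal N^{\rm far}(U+v)\in\mathcal H$ has size and Lipschitz constant at most $C\varepsilon$.

*The third term.* For fixed $z$, apply the second part of Lemma 2.2 to $R^{1-\gamma}d_zv$, which is bounded by $C|v|_*$. For $j=k-1$ and $j=k$,
$$\|G_z(v)-G_z(\tilde v)\|_{H^j_R}\le C\mathsf b\Big((|v|_*+|\tilde v|_*)\|d_z(v-\tilde v)\|_{H^j_R}+|v-\tilde v|_*\big(\|d_zv\|_{H^j_R}+\|d_z\tilde v\|_{H^j_R}\big)\Big).$$
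The case $j=k$ controls the integral in $\|\cdot\|_\flat$. The case $j=k-1$ controls the supremum, since $\|d_zv\|_{H_R^{k-1}}\le CR^{1/4}\|v\|_{\mathcal H}$. Hence
$$\|G(v)-G(\tilde v)\|_\flat\le C\big(|||v|||+|||\tilde v|||\big)\,|||v-\tilde v|||.$$

*The fixed point.* By Lemma 6.1 and the contraction principle, for small $\varepsilon$ equation (6.2) has a unique solution $v=v(\gamma,U)$ with $|||v|||\le\sqrt\varepsilon$.

The map $\mathcal T=K\Pi v(\gamma,U)$ is continuous on $\mathcal Z$. Indeed, along a convergent sequence in $\mathcal Z$, a subsequence of the solutions converges weakly in $\mathcal H$ and in $C^2_{\rm loc}$. The limit solves (6.2) and obeys the same bound, so uniqueness identifies it.

For small $\varepsilon$, the map $\mathcal T$ takes values in $B_E$. Proposition 3.1 provides a triple with $K\Pi v=h$. Adding $\Lambda U-\mathcal N_0U=h$ to (6.2), we find that $V=U+v$ solves the truncated version of (2.1).

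These solutions satisfy (1.3) and are bounded in $C^3_{\rm loc}$, uniformly in $\kappa$. Letting $\kappa\to0$ along a subsequence gives a solution of (2.1) with $\gamma\le\gamma_*$. Finally, we take $s_0\ge\gamma_*$. ∎

## 7. Blow-up of variational solutions

Fix $s$, $\gamma$ and $V$. Constants may now depend on all the data. Assume $x_0=0$, and let $u$ be a variational solution with $|u_0|\le1$. Write
$$u(x,t)=R^\gamma W(x/R,\tau),\qquad R=e^{-\tau},\qquad R^\theta=\theta(T-t)/c_\varepsilon.$$
The initial time corresponds to some $\tau_0$, which is large when $T$ is small.

We integrate over pairs with $|y|\le|y'|$, against $d\pi=c_\varepsilon|y-y'|^{-N-sp}dy\,dy'$. We write $h'=h(y')$ and $\bar h=h-h'$.

For $|x-x'|\le\operatorname{diam}\Omega$, the $q$-phase is the $p$-phase multiplied by $a|\bar u|^{q-p}|x-x'|^{sp-s'q}$. The remaining part of the $q$-phase is a bounded source. Therefore
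$$\int(\partial_\tau W+\Lambda W)\cdot\varphi+\iint(1+\mathsf k)J(\bar W)\cdot\bar\varphi\,d\pi=\int F\cdot\varphi \tag{7.1}$$
for test maps of finite energy vanishing outside $\Omega/R$. Here, with $\eta=\min\{sp-s'q,1/4\}$,
$$0\le\mathsf k\le C\min\{1,R|y-y'|\}^\eta,\qquad|F|\le CR^{1-\varepsilon}\le C\rho^{\varepsilon-1}\ \text{ in }\Omega/R.$$
The chain rules used below are justified in the variables $(x,t)$, by Lemma 2.1.

Let $\chi\in C_c^\infty(\Omega)$ be a cutoff which equals $1$ near $0$ and is supported in a small ball. Put $V_\chi=\chi(Ry)V$ and $w=W-V_\chi$. By (1.3), $|\bar V_\chi|\le C|y-y'|$ and
$$|(\partial_\tau+\Lambda)V_\chi-\mathcal N_\varepsilon V_\chi|=|\chi(Ry)\mathcal N_\varepsilon V-\mathcal N_\varepsilon V_\chi|\le CR^{1/2}. \tag{7.2}$$
Indeed, for $|y|\le c/R$ only jumps longer than $c/R$ contribute. For $|y|\ge c/R$, both terms are $O(\rho^{\varepsilon-3/4})$.

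### 7.1. Weighted Caccioppoli inequalities

Let $\omega_l=\rho^{-N-l}$, $d\nu=\rho^{-N}dy$ and $\tilde h=h/\rho$. Define
$$\|h\|_l^l=\int\omega_l|h|^l\,dy=\int|\tilde h|^ld\nu,\qquad\mathcal E_l(h)=\iint\omega_l'\,(|h|+|h'|)^{l-2}|\bar h|^p\,d\pi.$$
Since $\gamma<1$, the norms $\|V_\chi\|_l$ are bounded in $\tau$. A pair is *near* if $|y-y'|\le4\rho(y)$, and *far* otherwise. Note that $|\bar\omega_l|\le C\omega_l\min\{1,|y-y'|/\rho\}$.

**Lemma 7.1.** *For $l\ge2$ and $\iota>0$,*
$$\int\rho^{\varepsilon-2}|\tilde h|^{l+p-2}d\nu\le\iota\,\mathcal E_l(h)+C_\iota\|h\|_2^{l+p-2},$$
$$\iint|\bar h|^{p-1}|h|^{l-1}|\bar\omega_l|\,d\pi\le\iota\,\mathcal E_l(h)+C_\iota\|h\|_2^{l+p-2}+C\|h\|_{p-1}^{p-1}\int\rho^{\varepsilon-2}|\tilde h|^{l-1}d\nu.$$

*Proof.* On a fixed ball or annulus, compact embedding and interpolation give $\|v\|_{L^p}^p\le\iota[v]_{W^{s,p}}^p+C_{\iota,r}\|v\|_{L^r}^p$ for every $r>0$. Apply this to $v=|h|^{(l+p-2)/p}$ on each rescaled shell $\{2^i\le\rho<2^{i+1}\}$. After weighting, the lower order term is at most $C_\iota2^{i(\varepsilon-2)}\|h\|_2^{l+p-2}$. Summation gives the first inequality.

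For the second, near pairs reduce to the first inequality by Young's inequality. For far pairs, use $|\bar h|\le|h|+|h'|$. The term with $|h|$ again reduces to the first inequality. For the term with $|h'|$, use
$$\int_{\rho'\ge\rho}|h'|^{p-1}\rho'^{-N-sp}dy'\le\rho^{\varepsilon-1}\|h\|_{p-1}^{p-1}.\qquad∎$$

**Lemma 7.2.** *There is $a_0>0$ with the following property. Suppose $\|w(\tau_0)\|_{2p}\le1$. As long as $\|w\|_2\le a_0$, we have*
$$\|w\|_{p-1}^{p-1}\le C\|w\|_2^{(p+1)/(p-1)}, \tag{7.3}$$
$$\frac12\frac d{d\tau}\|w\|_2^2+(1-\gamma)\|w\|_2^2+c\mathcal D\le C\int\rho^{-1/2}|\tilde w|^2d\nu+C\|w\|_2^{2p/(p-1)}+Ce^{-2\eta\tau}, \tag{7.4}$$
*where $\mathcal D=\iint\omega_2'\big(|\bar V_\chi|^{p-2}|\bar w|^2+|\bar w|^p\big)d\pi$.*

*Proof.* Let $l=2p$ and test (7.1) with $\omega_l|W|^{l-2}W$. We use the product rule $\overline{\omega h}=\omega'\bar h+\bar\omega h$. The term with $\Lambda$ equals $\int(1-\gamma+O(\rho^{-2}))|\tilde W|^ld\nu$. The principal diffusion term is at least $c\,\mathcal E_l(W)$. Lemma 7.1 absorbs all other terms, and gives
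$$\frac1l\frac d{d\tau}\|W\|_l^l+(1-\gamma)\|W\|_l^l\le C\qquad\text{as long as }\|w\|_2+\|w\|_{p-1}\le1.$$
During that time $\|w\|_{2p}\le C$, and Hölder's inequality gives (7.3). If $a_0$ is small, (7.3) keeps $\|w\|_2+\|w\|_{p-1}$ below $1/2$, which closes the argument.

Next subtract the equation for $V_\chi$ from (7.1), and test with $\omega_2w$. Monotonicity of $J$ produces $c\mathcal D$. The terms containing $\bar\omega_2$ are bounded by
$$C\iint\big(|\bar V_\chi|^{p-2}|\bar w|+|\bar w|^{p-1}\big)|w||\bar\omega_2|\,d\pi.$$
The second summand is controlled by Lemma 7.1 and (7.3). In the first, near pairs contribute at most $\iota\mathcal D+C_\iota\int\rho^{\varepsilon-2}|\tilde w|^2d\nu$. Far pairs contribute at most
$$C\int\rho^{\varepsilon-2}|\tilde w|^2d\nu+C\int\rho^{-1}|\tilde w|\,d\nu\int\rho^{\varepsilon-1}|\tilde w|\,d\nu\le C\int\rho^{-1/2}|\tilde w|^2d\nu.$$
The remaining contribution of $\mathsf k$ is at most
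$$\iint\mathsf k|\bar V_\chi|^{p-1}\big(\omega_2'|\bar w|+|\bar\omega_2||w|\big)d\pi\le\iota\mathcal D+C_\iota R^{2\eta}+CR^\eta\int\rho^{-1}|\tilde w|\,d\nu.$$
The last term also bounds the contributions of $F$ and (7.2). Young's inequality now gives (7.4). ∎

### 7.2. Linearization

Let $\mathcal X=\{\|v\|_2<\infty\}$, and consider
$$\int(\partial_\tau v+\Lambda v)\cdot\varphi+\iint DJ(\bar V)\bar v\cdot\bar\varphi\,d\pi=0\qquad(\varphi\in C_c^\infty). \tag{7.5}$$
The energy space consists of those $v\in\mathcal X$ with $\iint\omega_2'|\bar V|^{p-2}|\bar v|^2d\pi<\infty$. By (1.3), it agrees locally with $H^{1-\varepsilon/2}$. Cutting off and mollifying shows that $C_c^\infty$ is dense in it.

The estimates above show that the form obtained by testing with $\omega_2\varphi$ is bounded and satisfies Gårding's inequality. After undoing the dilation, J.-L. Lions' theorem for such forms gives unique energy solutions of (7.5). They define a semigroup $\mathsf T(t)$ on $\mathcal X$, and satisfy the analogue of (7.4) without its last two terms.

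If $v_j\rightharpoonup0$ in $\mathcal X$, the Aubin–Lions lemma gives $\mathsf T(t)v_j\to0$ in $L^2_{\rm loc}$ of space-time. The linear energy inequality then yields
$$\limsup\|\mathsf T(1)v_j\|_2\le e^{-(1-\gamma)}\limsup\|v_j\|_2.$$
So the essential spectral radius of $\mathsf T(1)$ is at most $e^{-(1-\gamma)}$.

Choose $0<\delta<\min\{1-\gamma,\eta\}$ such that the circle of radius $e^{-\delta}$ misses the spectrum of $\mathsf T(1)$. Let $P$ be the spectral projection for the exterior of this circle. It has finite rank. The semigroup $e^{\delta t}\mathsf T(t)$ decays exponentially on $\ker P$ and expands exponentially on $P\mathcal X$. Put $\hat w=e^{\delta\tau}w$.

**Lemma 7.3.** *There is $L>0$ such that $\mathsf S=e^{\delta L}\mathsf T(L)|_{P\mathcal X}$ satisfies $\|\mathsf S^{-1}\|\le1/2$, and such that the following holds for all large $K$, provided $\tau_0$ is large in terms of $K$. Suppose the hypotheses of Lemma 7.2 hold on $[\tau_0,\tau]$, and*
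$$\|\hat w(\tau)\|_2\le K,\qquad\|P\hat w(\tau)\|_2\le1.$$
*Then these hypotheses hold up to $\tau+L$, we have $\|\hat w\|_2\le C_{K,L}$ on $[\tau,\tau+L]$, and*
$$\|\hat w(\tau+L)\|_2\le K,\qquad\|P\hat w(\tau+L)-\mathsf SP\hat w(\tau)\|_2\le\tfrac14. \tag{7.6}$$

*Proof.* Gronwall's lemma and (7.4) give the first two assertions. They also give $\int_\tau^{\tau+L}\mathcal D\le C_{K,L}e^{-2\delta\tau}$.

Suppose (7.6) fails for solutions $w_j$ and times $\tau_j\to\infty$. Put $v_j(t)=\hat w_j(\tau_j+t)$, and test the equation with $\varphi$ supported in a fixed ball. The error made in linearizing $J$ is at most
$$Ce^{\delta\tau_j}\iint\big(|\bar V_\chi|^{p-3}|\bar w_j|^2+|\bar w_j|^{p-1}\big)|\bar\varphi|\,d\pi\le Ce^{\delta\tau_j}\|\varphi\|_{C^1}\big(\mathcal D+\|w_j\|_2^2+\|w_j\|_{p-1}^{p-1}\big).$$
Here we used that $|\bar\varphi|\le C\|\varphi\|_{C^1}|\bar V|$ on bounded sets, by (1.3). By (7.3), this error tends to zero in $L^1(0,L)$. So do the errors from $\mathsf k$, $F$ and (7.2), because $\delta<\eta$.

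By the Aubin–Lions lemma, a subsequence of $v_j$ converges in $L^2_{\rm loc}$ of space-time, and weakly in $\mathcal X$ at every time. Uniqueness for (7.5) identifies the limit as $e^{\delta t}\mathsf T(t)v_0$, where $\|v_0\|_2\le K$ and $\|Pv_0\|_2\le1$. As $P$ has finite rank, the second inequality in (7.6) holds for large $j$.

The limit has norm at most $CKe^{-ct}+C_L$ on $[0,L]$, for some $0<c\le1-\gamma-\delta$. The integral on the right of (7.4) passes to the limit, since $\rho^{-1/2}\to0$ at infinity. Therefore
$$\limsup\|v_j(L)\|_2^2\le e^{-2cL}K^2+C\int_0^Le^{-2c(L-t)}\big(CKe^{-ct}+C_L\big)^2dt\le C(1+L)e^{-2cL}K^2+C_L'.$$
This is less than $K^2$ if first $L$ and then $K$ are chosen large, a contradiction. ∎

### 7.3. Proof of Theorem 1.2

By density, there is a linear map $\mathsf I:P\mathcal X\to C_c^\infty$ with $P\mathsf I=\mathrm{Id}$. Take $K\ge\|\mathsf I\|+1$ as in Lemma 7.3, and take $\tau_0$ large.

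Choose $W_*\in C_c^\infty(e^{\tau_0}\Omega)$ so that $h=e^{\delta\tau_0}(W_*-V_\chi(\tau_0))$ is uniformly very small. For $\xi$ in the closed unit ball of $P\mathcal X$, prescribe
$$W(\tau_0)=W_*+e^{-\delta\tau_0}\mathsf I(\xi-Ph).$$
The corresponding $u_0$ belongs to $C_c^\infty(\Omega;\mathbb R^{N+1})$. It satisfies $|u_0|\le1$, because $\chi$ has small support and $\tau_0$ is large. Also $\|w(\tau_0)\|_{2p}\le1$, $\|\hat w(\tau_0)\|_2\le K$ and $P\hat w(\tau_0)=\xi$.

By Lemma 2.1, the vectors $\xi_j=P\hat w(\tau_0+jL)$ depend continuously on $\xi$. Let $e_j(\xi)$ be the radial projection of $\xi_{j+1}-\mathsf S\xi_j$ onto the closed ball of radius $1/4$. Brouwer's theorem gives a point with
$$\xi=-\sum_{j\ge0}\mathsf S^{-j-1}e_j(\xi).$$

For this $\xi$, we claim that for every $j$,
$$\xi_j=-\sum_{i\ge j}\mathsf S^{j-i-1}e_i\qquad\text{and}\qquad\|\hat w(\tau_0+jL)\|_2\le K.$$
This holds for $j=0$. If it holds up to $j$, then $\|\xi_j\|_2\le1/4$, so Lemma 7.3 applies. It gives $e_j=\xi_{j+1}-\mathsf S\xi_j$ and the norm bound at the next time. This proves the claim for $j+1$.

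Consequently $\|w(\tau)\|_2\le Ce^{-\delta\tau}$ for all $\tau\ge\tau_0$, and
$$R^{-\gamma}u(R\,\cdot,t)\longrightarrow V\qquad\text{in }L^2_{\rm loc}(\mathbb R^N)\text{ as }t\uparrow T.$$
By (1.3), $V$ is not constant on any ball. The oscillation bound of Theorem 1.2 follows. ∎
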